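\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\d}{\mathrm{d}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\0}{\mathbf{0}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Car}{Car}

\begin{document}

\title[K-stability in every characteristic]
{K-stability of smooth hypersurfaces\\ in every characteristic}
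\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth Fano hypersurface of degree at least three, over an
algebraically closed field of arbitrary characteristic, is uniformly K-stable,
by bounding the dimension of a space of truncated curves.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Much of the geometry of Fano hypersurfaces is known only for the general
hypersurface. Browning and Vishe \cite{BV} removed this restriction for spaces
of rational curves, when the degree is small enough, by passing to a finite
field and counting polynomial solutions. We shall use a passage of the same
kind to remove it for K-stability, with no condition on the degree beyond the
Fano condition, and none on the characteristic.

Let $k$ be an algebraically closed field and let $X\subset\PP^n_k$ be a smooth
hypersurface of degree $d\leq n$, with equation $F=0$. Its Fano index is
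$$
r=n+1-d.
$$
A \emph{divisor over $X$} is a smooth irreducible divisor $E$ on a smooth
variety $Y$ equipped with a birational morphism $\pi:Y\to X$, which need not be
proper. Its log discrepancy is $A(E)=1+\ord_E K_{Y/X}$. Put
$R_m=H^0(X,\cO_X(m))$, and for $s\in R_m$ write $v(s)=\ord_E\pi^*s$, with
$v(0)=\infty$. The average order of vanishing along $E$ is
$$
S(E)=\lim_{m\to\infty}S_m(E),\qquad
S_m(E)=\frac{1}{m\dim R_m}\sum_{j\geq1}\dim\{s\in R_m: v(s)\geq j\},
$$
and the \emph{stability threshold} of $X$ is
$$
\delta(X)=\inf_E\frac{A(E)}{rS(E)}.
$$
Over $\CC$, work of Fujita and Odaka \cite{FO} and of Blum and Jonsson
\cite{BJ} shows that $X$ is uniformly K-stable if and only if $\delta(X)>1$. In
positive characteristic we take this inequality as the definition.

A folklore conjecture, recorded by Xu and Zhuang \cite[Problem 6]{XZ}, predicts
that $X$ is K-stable whenever $k=\CC$ and $d\geq3$. For general $X$ this follows
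from the case of the Fermat hypersurface (see \cite{AGP,Zhuang}). For arbitrary
smooth $X$ it was proved by Tian \cite{Tian90} for cubic surfaces and by Fujita
\cite{Fujita} when $r=1$. Abban and Zhuang \cite{AZ1,AZ2} proved it when $r=2$,
and when $r\geq3$ and $\dim X\geq r^3$. Cubic threefolds and fourfolds were
settled by Liu and Xu \cite{LX} and by Liu \cite{Liu}. Spotti and Sun \cite{SS}
reduced the case of all cubics to a gap conjecture for local volumes, a proof of
which has been announced in \cite{ODP}. Quartics are the subject of the recent
preprint \cite{quartic}.

Our main result covers every degree, dimension and characteristic. Let
\begin{equation}\label{eq:eps}
\kappa=(d-1)^{n+1},\qquad \ve=\big(2(n+1)\kappa\big)^{-(n+1)}.
\end{equation}

\begin{theorem}\label{thm:main}
Let $X\subset\PP^n$ be a smooth hypersurface of degree $d$, with
$3\leq d\leq n$, over an algebraically closed field of any characteristic. Then
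$$
\delta(X)\geq\frac{n(r+\ve)}{r(n+\ve)}>1.
$$
\end{theorem}

The characteristic may be smaller than $d$, or divide it, and $X$ is not
assumed to be Frobenius split. A K-stable complex Fano manifold has a
K\"ahler--Einstein metric, by Chen, Donaldson and Sun \cite{CDS} and Tian
\cite{Tian15}. Since hyperplanes and quadrics are homogeneous, the case $k=\CC$
has the following consequence.

\begin{corollary}
Every smooth complex Fano hypersurface has a K\"ahler--Einstein metric.
\end{corollary}

We have not tried to optimise $\ve$. The computation of Abban and Zhuang
\cite{AZ1} at a generalised Eckardt point shows that it cannot be taken larger
than $d-2$, and we do not reach this value. Nor does our method treat complete
intersections of higher codimension, for which the general member is handled in
\cite{CDG}.

The proof uses no resolution of singularities, vanishing theorems or minimal
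model theory. After spreading out, we may suppose that $k=\overline{\FF}_p$.
There are then two main steps. The first concerns the defect $nS(E)-A(E)$, which
is defined through forms of arbitrarily large degree. We use the Cartier
operator to show that it is already visible in forms of degree $d-1$, with
prescribed restrictions to any given line (Theorem \ref{thm:line}). The second
step bounds the dimension of a space of truncated curves on which all of these
forms are small (Theorem \ref{thm:dim}). A point count, together with the
Lang--Weil estimate \cite{LW}, bounds the same dimension from below in terms of
$A(E)$.

Several of the ingredients have a history. Bases compatible with both a
valuation and a flag are the basic tool of Abban and Zhuang \cite{AZ1}. The
formula for the Cartier operator on a hypersurface underlies Fedder's criterion
\cite{Fedder}, and testing it on the lowest term along a flag is an idea of
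Lakshmibai, Mehta and Parameswaran \cite{LMP}. The interpretation of $A(E)$ as
the codimension of a set of arcs is due to Ein, Lazarsfeld and Musta\c{t}\u{a}
\cite{ELM}. Finally, Lemma \ref{lem:rank} is a variant of the classical argument
that the Gauss map of a smooth hypersurface is finite.

\section{Spreading out}

Fix a divisor $E$ over $X$. On shrinking $Y$, we may assume that $\pi$ is an
open immersion on $Y\setminus E$ and that $E$ is cut out by one equation. Since
$r+d-1=n$, Theorem \ref{thm:main} amounts to the inequality
\begin{equation}\label{eq:goal}
(d-1)A(E)\geq(r+\ve)\big(nS(E)-A(E)\big).
\end{equation}

The data $X,Y,\pi,E$ are defined over a finitely generated subring
$\Lambda\subset k$. After localising $\Lambda$, we may suppose that $X$, $Y$ and
$E$ are smooth over $\Lambda$, with geometrically irreducible fibres, and that
every fibre of $E$ is a divisor over the corresponding fibre of $X$, with the
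same log discrepancy. Let $\mathfrak m$ be a maximal ideal, so that
$\Lambda/\mathfrak m$ is finite. A subspace of $R_m$ whose elements vanish to
order at least $j$ along $E$ specialises to a subspace of the same dimension
whose elements vanish to order at least $j$ along $E_{\mathfrak m}$. Hence
$S(E_{\mathfrak m})\geq S(E)$, and it is enough to prove \eqref{eq:goal} for the
geometric fibre above $\mathfrak m$.

From now on $k=\overline{\FF}_p$. We write $A=A(E)$, $S=S(E)$ and $N=n+1$, and we
identify $R_{d-1}$ with the space of forms of degree $d-1$ in $x_0,\dots,x_n$.
We may assume that $nS>A$, since \eqref{eq:goal} is otherwise trivial. Let
$\lambda$ and $u$ be positive integers such that
\begin{equation}\label{eq:u}
(d-1)u\leq\lambda(nS-A).
\end{equation}
Put $\cO=k[t]/(t^{du})$ and $J=\cO^N$. We view $J$ as an affine space of
dimension $Ndu$ over $k$, and codimensions of its subvarieties are taken in $J$.
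For $a\in\cO$, the notation $\ord a\geq j$ means that $t^j$ divides $a$. Our
space of truncated curves is the closed set
$$
\cH=\left\{\x\in J:
\begin{array}{l}
F(\x)=0,\\
\ord g(\x)\geq\min\{\lambda v(g),du\}\text{ for all }g\in R_{d-1}
\end{array}\right\}.
$$

\begin{theorem}\label{thm:dim}
Assume that \eqref{eq:u} holds. Then every irreducible component of $\cH$ which
is not contained in $tJ$ has codimension at least $(N+\ve)u$.
\end{theorem}

This is to be compared with the following estimate in the other direction.

\begin{lemma}\label{lem:count}
The set $\cH\setminus tJ$ has a component of codimension at most
$du+\lambda A$.
\end{lemma}

\begin{proof}
Let $\widehat X$ be the affine cone over $X$ with its vertex removed, which is
smooth of dimension $n$. Let $\widehat E\subset\widehat Y$ be the pullbacks of
$E\subset Y$ to $\widehat X$. Take a large finite field $\FF_q$ over which
everything is defined. We give the $\FF_q[[t]]$-points of a smooth $n$-fold the
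usual measure, for which a residue class modulo $t^j$ has mass $q^{-nj}$.

Consider the points of $\widehat Y(\FF_q[[t]])$ which meet $\widehat E$ to order
exactly $\lambda$. By the Lang--Weil estimate they form a set of measure
$\gg q^{-\lambda}$, with an implied constant independent of $q$. The map to
$\widehat X(\FF_q[[t]])$ is injective on this set, and its Jacobian has absolute
value $q^{-\lambda(A-1)}$. The image therefore has measure $\gg q^{-\lambda A}$,
and so it meets $\gg q^{ndu-\lambda A}$ residue classes modulo $t^{du}$. Each of
these classes belongs to $\cH\setminus tJ$. Letting $q\to\infty$, we find that
$\dim(\cH\setminus tJ)\geq ndu-\lambda A$.
\end{proof}

Theorem \ref{thm:dim} and Lemma \ref{lem:count} give $\lambda A\geq(r+\ve)u$. We
obtain \eqref{eq:goal} on letting $u/\lambda$ tend to $(nS-A)/(d-1)$. Thus it
remains to prove Theorem \ref{thm:dim}.

\section{The Cartier operator}

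Let $Q>1$ be a power of $p$. We write $\Car$ for the corresponding iterate of
the Cartier operator, acting on rational differential forms of top degree on a
smooth variety over $k$ (see \cite[\S1.3]{BK}). It is additive, it satisfies
$\Car(h^Q\eta)=h\Car(\eta)$, and it does not depend on a choice of coordinates.
If $z_1,\dots,z_l$ are \'etale coordinates and
$\d z/z=\bigwedge_i \d z_i/z_i$, then for $\gamma\in\ZZ^l$ we have
\begin{equation}\label{eq:cartier}
\Car\left(z^{\gamma}\frac{\d z}{z}\right)=
\begin{cases}
z^{\gamma/Q}\,\dfrac{\d z}{z}&\text{if $\gamma\in Q\ZZ^l$,}\\[1ex]
0&\text{otherwise.}
\end{cases}
\end{equation}
This rule may be applied term by term to power series.

For $G\in k[x_0,\dots,x_n]$, define the polynomial $T(G)$ by
$\Car(G\,\d\x)=T(G)\,\d\x$, where $\d\x=\d x_0\wedge\dots\wedge\d x_n$. If $\Phi$
is a form of degree $n(Q-1)+d-1$, then \eqref{eq:cartier} shows that
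$$
g=T(F^{Q-1}\Phi)
$$
is a form of degree $d-1$, possibly zero. We have
$\Car(\Phi\,\d\x/F)=g\,\d\x/F$. Let $\omega$ be the Poincar\'e residue of
$\d\x/F$, which is a nowhere vanishing form on the locus where $F=0$ and
$\nabla F\neq\0$. Taking $F$ as one of the coordinates in \eqref{eq:cartier}, we
see that $\Car$ commutes with taking the residue. Hence
\begin{equation}\label{eq:residue}
\Car(\Phi\omega)=g\omega.
\end{equation}

\begin{lemma}\label{lem:order}
In this notation we have $v(g)+A\geq(v(\Phi)+A)/Q$.
\end{lemma}

\begin{proof}
Choose local parameters $z_1,\dots,z_n$ on $\widehat Y$ at a point of
$\widehat E$, such that $z_1$ is an equation of $\widehat E$. The pullback of
$\Phi\omega$ is $\phi\,\d z/z$, where $\phi$ has order $v(\Phi)+A$ in $z_1$. The
corresponding coefficient of $g\omega$ has order $v(g)+A$. Now apply
\eqref{eq:cartier} and \eqref{eq:residue}.
\end{proof}

For plane curves we shall also need to know when equality holds.

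\begin{lemma}\label{lem:curve}
Let $\bar F$ and $\bar\Phi$ be forms in $x_0,x_1,x_2$ of degrees $d$ and
$2Q+d-3$, and put $\bar g=T(\bar F^{Q-1}\bar\Phi)$, where $T$ is taken in three
variables. Let $P$ be a smooth point of the curve $\bar F=0$, with
$x_1(P)\neq0$, and let $j\geq1$. Orders of vanishing on this curve satisfy the
following.
\begin{itemize}
\item[(i)] If $\ord_P\bar\Phi\geq Qj$, then $\ord_P\bar g\geq j$.
\item[(ii)] If $\ord_P\bar\Phi=Qj-1$, then $\ord_P\bar g=j-1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $z$ be a uniformiser at $P$. Then $z$ and $x_1$ are \'etale coordinates on
the cone above $P$. By homogeneity we have
$$
\bar\Phi\omega=x_1^{2Q}\phi(z)\,\frac{\d z}{z}\wedge\frac{\d x_1}{x_1},
$$
where $\phi=\sum c_iz^i$ has order $\ord_P\bar\Phi+1$. The identity
\eqref{eq:residue} holds for $\bar F$, with the same proof. It shows that
$\bar g\omega$ is given by the same expression, with $x_1^{2Q}\phi(z)$ replaced
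by $x_1^2\sum c_{Qi}^{1/Q}z^i$. Both parts follow.
\end{proof}

\section{Interpolation along a line}

The aim of this section is to produce forms of degree $d-1$ which vanish to high
order along $E$. The linear factors in the next result need not be distinct.

\begin{theorem}\label{thm:line}
Let $\ell\subset\PP^n$ be a line which is not contained in $X$, and write
$F|_\ell=L_1\cdots L_d$, for linear forms $L_i$ on $\ell$. Then there exist
$g_1,\dots,g_d\in R_{d-1}$ such that $g_i|_\ell=F|_\ell/L_i$ for each $i$, and
$$
v(g_1)+\dots+v(g_d)\geq d(nS-A).
$$
\end{theorem}

\begin{proof}
Let $\Gamma$ be the scheme $X\cap\ell$ and let $P_i$ be the zero of $L_i$. For
$P\in\Gamma$, let $m_P$ be the length of $\cO_{\Gamma,P}$. Choose a plane
$\Pi\supset\ell$ which lies in none of the tangent hyperplanes $T_{P_i}X$. Then
the curve $C=X\cap\Pi$ is smooth along $\Gamma$. We take coordinates in which
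$$
\Pi=\{x_3=\dots=x_n=0\},\qquad \ell=\{x_2=\dots=x_n=0\},
$$
and in which $(1:0:\dots:0)\notin X$. Thus $x_1$ does not vanish on $\Gamma$, and
$x_2$ has order $m_P$ at each $P\in\Gamma$, as a form on $C$.

\subsection*{Step 1: a compatible basis}
Let $m$ be a large integer. Every element of $R_m$ has a unique representative
$$
s=\sum_{\alpha=(\alpha_2,\dots,\alpha_n)}
s_\alpha(x_0,x_1)\,x_2^{\alpha_2}\cdots x_n^{\alpha_n},
$$
whose degree in $x_0$ is less than $d$. Order the indices $\alpha$
lexicographically, comparing $\alpha_n$ first and $\alpha_2$ last. The
\emph{index} of $s\neq0$ is the least $\alpha$ with $s_\alpha\neq0$. The index
defines one filtration of $R_m$, and $v$ defines another. Any two filtrations of
a finite-dimensional vector space admit a common adapted basis, and we fix one.
The values of $v$ on this basis add up to $mS_m(E)\dim R_m$.

Suppose that $|\alpha|\leq m-d+1$. Setting $x_1=1$ identifies the space of
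possible coefficients $s_\alpha$ with $\bigoplus_P\cO_{\Gamma,P}$. Hence exactly
$d$ basis elements have index $\alpha$, and their coefficients $s_\alpha$ form a
basis of this space. Some term in the expansion of the corresponding determinant
is non-zero. We may therefore label these elements
$s_{\alpha,1},\dots,s_{\alpha,d}$, in such a way that the coefficient belonging
to $s_{\alpha,i}$ has non-zero image in $\cO_{\Gamma,P_i}$.

The number of indices with $|\alpha|\leq m-d+1$ is $M=\binom{m-d+n}{n-1}$, and
their sum is $(b,\dots,b)$, where
$$
b=\frac{(m-d+1)M}{n}.
$$
Let $G_i=\prod_\alpha s_{\alpha,i}$ be the product over these indices, which is a
form of degree $mM$. There are $O(m^{n-2})$ further basis elements, and
$v(s)=O(m)$ for all non-zero $s\in R_m$. Here and below the implied constants do
not depend on $m$. Since $\dim R_m\geq dM$, it follows that
\begin{equation}\label{eq:product}
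v(G_1)+\dots+v(G_d)\geq dM\big(mS_m(E)-O(1)\big).
\end{equation}
Regard $G_i$ as a polynomial in $x_3,\dots,x_n$ over $k[x_0,x_1,x_2]$. Its
lexicographically lowest term is the product of the lowest terms of its factors.
It therefore has the shape
$$
(x_3\cdots x_n)^b\,x_2^b\,G_i'(x_0,x_1,x_2),
$$
where $G_i'$ has degree $b+(d-1)M$ and vanishes at $P_i$, on $C$, to some order
$\rho_i\leq dM$.

\subsection*{Step 2: applying the Cartier operator}
Let $Q$ be a power of $p$ which is large in terms of $m$, and put
$$
a=\left\lfloor\frac{nQ}{(m+3nd^2)M}\right\rfloor,\qquad a'=adM+1.
$$
Then $a\geq1$ and
\begin{equation}\label{eq:room}
ab\leq Q-3d^2aM.
\end{equation}
Fix $i$. Let $K_i\in k[x_0,x_1]$ be the product of those $L_j$ for which
$P_j\neq P_i$. Let $U_i$ be a linear form in $x_0,x_1,x_2$ which has a simple
zero at $P_i$ on $C$. We set
$$
\Phi_i=G_i^a\,(x_3\cdots x_n)^{Q-1-ab}\,x_2^{Q-ab-a'}\,K_i^{a'}\,
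U_i^{a'm_{P_i}-1-a\rho_i}\,x_1^{\nu},
$$
where $\nu$ is chosen so that $\Phi_i$ has degree $n(Q-1)+d-1$. Counting degrees,
we find that
$$
\nu\geq Q-ab-(d-1)aM-(2d-1)a'.
$$
By \eqref{eq:room} and the bound $\rho_i\leq dM$, all the exponents are
non-negative. The lowest term of $\Phi_i$ is $(x_3\cdots x_n)^{Q-1}\bar\Phi_i$,
where
$$
\bar\Phi_i=x_2^{Q-a'}(G_i')^a\,K_i^{a'}\,U_i^{a'm_{P_i}-1-a\rho_i}\,x_1^\nu.
$$
This form has degree $2Q+d-3$. On $C$ it vanishes to order exactly
$Qm_{P_i}-1$ at $P_i$, and to order at least $Qm_P$ at every other point $P$ of
$\Gamma$.

Now put $g_i=T(F^{Q-1}\Phi_i)\in R_{d-1}$. By \eqref{eq:cartier}, the restriction
$g_i|_\Pi$ is obtained by applying $T$, in three variables, to the coefficient
of $(x_3\cdots x_n)^{Q-1}$ in $F^{Q-1}\Phi_i$. That coefficient is
$(F|_\Pi)^{Q-1}\bar\Phi_i$. By Lemma \ref{lem:curve}, the image of $g_i$ in
$\cO_{\Gamma,P}$ is zero when $P\neq P_i$, and spans the one-dimensional socle
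when $P=P_i$. The same is true of $F|_\ell/L_i$. A form of degree $d-1$ on $\ell$
is determined by its restriction to $\Gamma$. Hence, after multiplying $g_i$ by
a non-zero constant, we have $g_i|_\ell=F|_\ell/L_i$.

Lemma \ref{lem:order} gives $v(g_i)+A\geq av(G_i)/Q$. We deduce from
\eqref{eq:product} that
$$
v(g_1)+\dots+v(g_d)+dA\geq\frac{daM}{Q}\big(mS_m(E)-O(1)\big).
$$
The right hand side tends to $dnS$ if we let first $Q$ and then $m$ tend to
infinity. The left hand side is an integer, and so it is at least $dnS$ for a
suitable choice of $m$ and $Q$.
\end{proof}

\section{Independent gradients}

We now apply Theorem \ref{thm:line} to lines through suitable points. For an
integer $\mu$ with $0\leq\mu<u$, define
\begin{align*}
B_\mu&=\{g\in R_{d-1}:\lambda v(g)\geq du-\mu\},\\
W_\mu&=\left\{\x\in k^N:
\begin{array}{l}
F(\x)=0,\\
g(\x)=0\text{ for all $g\in R_{d-1}$ with }\lambda v(g)>(d-1)\mu
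\end{array}\right\}.
\end{align*}
The $B_\mu$ form an increasing sequence of vector spaces.

\begin{lemma}\label{lem:span}
Let $\x\in W_\mu$ be non-zero.
\begin{itemize}
\item[(i)] The vector $\nabla F(\x)$ belongs to
$\{\nabla g(\x):g\in B_\mu\}$.
\item[(ii)] If every element of $B_\mu$ vanishes at $\y\in k^N$, and
$F(\y)\neq0$, then $\nabla F(\x)\cdot\y=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\y$ be any vector with $\nabla F(\x)\cdot\y\neq0$. Since
$\nabla F(\x)\cdot\x=0$, the vectors $\x$ and $\y$ span a line $\ell$, on which
$F$ has a simple zero at $\x$. Apply Theorem \ref{thm:line}, with the factors
numbered so that $L_1(\x)=0$. Then $g_1(\x)\neq0$, whence
$\lambda v(g_1)\leq(d-1)\mu$. On the other hand, \eqref{eq:u} gives
$\sum_i\lambda v(g_i)\geq d(d-1)u$. Thus $g_i\in B_\mu$ for some $i\geq2$.

The restriction $g_i|_\ell=F|_\ell/L_i$ has a simple zero at $\x$, so that
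$\nabla g_i(\x)\cdot\y\neq0$. This proves (i), by linear algebra. If
$F(\y)\neq0$ then $g_i(\y)\neq0$, which proves (ii).
\end{proof}

For a finite-dimensional space $B$ of polynomials, the \emph{rank of $B$ at
$\x$} is the dimension of $\{\nabla g(\x):g\in B\}$. It is a lower semicontinuous
function of $\x$. The next lemma is the reason that we need forms of degree less
than $d$.

\begin{lemma}\label{lem:rank}
Let $Z\subset k^N$ be an irreducible variety on which $F$ vanishes, and let $B$
be a vector space of polynomials of degree less than $d$. Suppose that
$\nabla F(\x)\in\{\nabla g(\x):g\in B\}$ for general $\x\in Z$. Then $B$ has rank
at least $\dim Z$ at a general point of $Z$.
\end{lemma}

\begin{proof}
If $\rho$ is the rank in question, then the set
$$
\{(\x,g)\in Z\times B:\nabla F(\x)=\nabla g(\x)\}
$$
has dimension at least $\dim Z+\dim B-\rho$. Its fibres over $B$ are finite.
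Indeed, a fibre of positive dimension would have a point at infinity, at which
both $F$ and $\nabla F$ vanish, contrary to the smoothness of $X$. Hence
$\rho\geq\dim Z$.
\end{proof}

We close this section by converting independent gradients into codimension. The
\emph{centre} of an irreducible variety $\cM\subset J$ is the closure of its
image in $J/tJ=k^N$.

\begin{lemma}\label{lem:hensel}
Let $\cM\subset J$ be irreducible, with centre $Z$. Let $\sigma<N$ and let
$g_1,\dots,g_\sigma\in R_{d-1}$ have independent gradients at a general point of
$Z$. Suppose that $\ord g_i(\x)\geq e_i$ on $\cM$, where $1\leq e_i\leq du$.
\begin{itemize}
\item[(i)] We have $\codim\cM\geq e_1+\dots+e_\sigma$.
\item[(ii)] Let $V$ be the component of $\{g_1=\dots=g_\sigma=0\}$ containing
$Z$. Suppose that $g\in R_{d-1}$ does not vanish identically on $V$, and that
$\ord g(\x)\geq e$ on $\cM$, where $1\leq e\leq du$. Then
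$$
\codim\cM\geq e_1+\dots+e_\sigma+e/\kappa.
$$
\end{itemize}
\end{lemma}

\begin{proof}
For general linear forms $\xi_{\sigma+1},\dots,\xi_N$, the map
$$
\psi=(g_1,\dots,g_\sigma,\xi_{\sigma+1},\dots,\xi_N)
$$
is \'etale at a general point of $Z$. By Hensel's lemma, the induced map
$J\to J$ has finite fibres on a dense open subset of $\cM$. This proves (i).

In the setting of (ii), a general point $\z\in Z$ is an isolated solution of the
equations
$$
g=g_1=\dots=g_\sigma=0,\qquad \xi_j=\xi_j(\z)\quad(\sigma<j<N).
$$
By B\'ezout's theorem its multiplicity is at most $(d-1)^{\sigma+1}\leq\kappa$.
In the formal coordinates at $\z$ given by $\psi$, the function $g$ is therefore
a unit times a Weierstrass polynomial of degree at most $\kappa$ in
$\xi_N-\xi_N(\z)$.

Restrict attention to the dense open subset of $\cM$ lying over such points, and
fix the first $N-1$ coordinates of $\psi(\x)$. There are finitely many choices
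for $\z$. A monic polynomial of degree at most $\kappa$ over $k[[t]]$ can have
order at least $e$ at a point only if that point agrees with one of its roots to
order at least $e/\kappa$. Hence $\xi_N(\x)$ lies in finitely many classes modulo
$t^{\lceil e/\kappa\rceil}$, and (ii) follows.
\end{proof}

\section{The space of truncated curves}

We are ready to prove Theorem \ref{thm:dim}. Let $\cM_0$ be a component of $\cH$
which is not contained in $tJ$. Call a subset of $J$ \emph{stable} if it is
preserved by multiplication by $\cO$. The set $\cH$ is stable. Since $\cO$ is
irreducible and contains $1$, every irreducible component of a stable closed set
is stable.

We construct stable irreducible closed sets $\cM_1,\dots,\cM_u$ such that
\begin{equation}\label{eq:chain}
t\cM_{\mu+1}\subset\cM_\mu\subset\cM_{\mu+1}.
\end{equation}
Given $\cM_\mu$, let $Z_\mu$ be its centre and put $s_\mu=\dim Z_\mu$. The fibre
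$\cM_\mu\cap tJ$ of the map $\cM_\mu\to Z_\mu$ contains the irreducible set
$t\cM_\mu$. Choose a component of this fibre which contains $t\cM_\mu$. It has
dimension at least $\dim\cM_\mu-s_\mu$. We define $\cM_{\mu+1}$ to be its
preimage under the linear map $t:J\to tJ$, whose kernel has dimension $N$. Then
\eqref{eq:chain} holds, and $\codim\cM_{\mu+1}\leq\codim\cM_\mu-N+s_\mu$. Thus
\begin{equation}\label{eq:telescope}
\codim\cM_0\geq N\mu-\sum_{\nu<\mu}s_\nu+\codim\cM_\mu,
\end{equation}
for $0\leq\mu\leq u$.

Since $t^\mu\cM_\mu\subset\cH$, any $\x\in\cM_\mu$ satisfies
\begin{equation}\label{eq:orders}
\begin{split}
\ord F(\x)&\geq d(u-\mu),\\
\ord g(\x)&\geq\min\{\lambda v(g),du\}-(d-1)\mu,
\end{split}
\end{equation}
for all $g\in R_{d-1}$. In particular $Z_\mu\subset W_\mu$ when $\mu<u$. The
$Z_\mu$ are cones, and
$$
\{\0\}\neq Z_0\subset Z_1\subset\dots\subset Z_u.
$$
For $\mu<u$, Lemmas \ref{lem:span}(i) and \ref{lem:rank} show that $B_\mu$ has
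rank at least $s_\mu$ at a general point of $Z_\mu$. By semicontinuity, the same
is true at a general point of $Z_u$.

Let $s=s_{u-1}$, so that $1\leq s<N$. For $1\leq i\leq s$, let $\mu_i$ be the
least $\mu$ with $s_\mu\geq i$, and put $e_i=u-\mu_i$. Then
$$
u=e_1\geq\dots\geq e_s\geq1,\qquad \sum_{\nu<u}s_\nu=e_1+\dots+e_s.
$$
By the rank estimate, we may successively choose $g_i\in B_{\mu_i}$ so that
$g_1,\dots,g_s$ have independent gradients at a general point of $Z_u$. It
follows from \eqref{eq:orders} that $\ord g_i(\x)\geq e_i$ on $\cM_u$.

At this stage \eqref{eq:telescope} and Lemma \ref{lem:hensel}(i) already give
$\codim\cM_0\geq Nu$, which would show that $\delta(X)\geq1$. To gain the extra
term $\ve u$ we must use the hypothesis $d\geq3$.

Put $e_{s+1}=0$, and let $\sigma$ be the least index such that
$e_{\sigma+1}\leq e_\sigma/(2N\kappa)$. Write $e=e_\sigma$ and
$\mu=\mu_\sigma=u-e$. Then $s_\mu=\sigma$ and, recalling \eqref{eq:eps}, we have
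\begin{equation}\label{eq:gap}
\sum_{i>\sigma}e_i\leq\frac{e}{2\kappa},\qquad
\frac{e}{2\kappa}\geq\frac{u}{2\kappa(2N\kappa)^{\sigma-1}}\geq\ve u.
\end{equation}
In view of \eqref{eq:telescope}, the theorem will follow if we can show that
\begin{equation}\label{eq:gain}
\codim\cM_u\geq e_1+\dots+e_\sigma+e/\kappa.
\end{equation}
Let $V$ be the component of $\{g_1=\dots=g_\sigma=0\}$ which contains $Z_u$. It
has dimension $N-\sigma$. There are three cases to consider.

\subsection*{Case 1: some $g\in B_\mu$ does not vanish on $V$}
By \eqref{eq:orders} we have $\ord g(\x)\geq e$ on $\cM_u$. Hence
\eqref{eq:gain} follows from Lemma \ref{lem:hensel}(ii).

\subsection*{Case 2: $B_\mu$ vanishes on $V$ but $F$ does not}
Let $B$ be the span of the linear forms $\y\mapsto\nabla F(\x)\cdot\y$, for
$\x\in Z_\mu$. Lemma \ref{lem:rank} shows that $\dim B\geq s_\mu=\sigma$, and
Lemma \ref{lem:span}(ii) shows that $B$ vanishes on $V$. Comparing dimensions, we
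see that $V$ is the linear space cut out by $B$.

At a general point of $Z_\mu\subset V$ the space $B_\mu$ has rank at least
$\sigma$, and so it generates the ideal of $V$ in the local ring there. By
\eqref{eq:orders}, every element of $B_\mu$ has order at least $de$ on $\cM_\mu$.
The same is therefore true of every element of $B$, first on a dense open subset
of $\cM_\mu$ and then on all of it. Since $t^e\cM_u\subset\cM_\mu$, the elements
of $B$ have order at least $(d-1)e\geq2e$ on $\cM_u$. So does $g_\sigma$, which
lies in the ideal they generate. Applying Lemma \ref{lem:hensel}(i) with $2e$ in
place of $e_\sigma$, we obtain \eqref{eq:gain}.

\subsection*{Case 3: $F$ vanishes on $V$}
At a general point of $V$, the vector $\nabla F$ is a linear combination of
$\nabla g_1,\dots,\nabla g_\sigma$. Hence Lemma \ref{lem:rank} gives
$\dim V\leq\sigma=\dim Z_\mu$. It follows that $V=Z_u=Z_\mu$ and $N=2\sigma$.

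In this case we argue directly with $\cM_\mu$. By \eqref{eq:orders} we have
$\ord g_i(\x)\geq e_i+(d-1)e$ on $\cM_\mu$, for $i\leq\sigma$. Moreover,
$\sum_{\nu<\mu}s_\nu=\sum_{i\leq\sigma}(e_i-e)$. Thus \eqref{eq:telescope} and
Lemma \ref{lem:hensel}(i) yield
$$
\codim\cM_0\geq N\mu+\sigma de=Nu+\sigma(d-2)e.
$$
This is at least $(N+\ve)u$, by \eqref{eq:gap}.

\medskip
This completes the proof of Theorem \ref{thm:dim}, and with it the proof of
Theorem~\ref{thm:main}.

\end{document}
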